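\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Perf}{\mathsf{Perf}}
\DeclareMathOperator{\Fun}{\mathsf{Fun}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\RHom}{\mathsf{RHom}}
\DeclareMathOperator{\Ind}{\mathsf{Ind}}
\DeclareMathOperator{\Supp}{\mathsf{Supp}}
\DeclareMathOperator{\Spec}{\mathsf{Spec}}
\DeclareMathOperator{\Mat}{\mathsf{Mat}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\md}{\mathsf{-mod}}
\newcommand{\Dc}{D^b_{\mathsf{coh}}}
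\newcommand{\RG}{\mathsf{R}\Gamma}
\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\kA}{\mathcal{A}}
\newcommand{\kC}{\mathcal{C}}
\newcommand{\kD}{\mathcal{D}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kJ}{\mathcal{J}}
\newcommand{\kO}{\mathcal{O}}
\newcommand{\kP}{\mathcal{P}}
\newcommand{\kT}{\mathcal{T}}
\newcommand{\kX}{\mathcal{X}}
\newcommand{\hC}{\widehat{\mathcal{C}}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\lar}{\longrightarrow}

\title[Descent for dg categories of finite type]{\'Etale descent for dg categories of finite type and coherent sheaves on algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that homotopy finiteness of a dg category over a field can be checked \'etale locally on any separated algebraic space of finite type over which the category is linear. As an application, we determine which algebraic stacks with affine diagonal over a perfect field have a homotopically finitely presented derived category of coherent sheaves.
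\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
Let $\kk$ be a field. Take two affine lines over $\kk$ and glue them along the complements of their origins. The gluing map $z \mapsto z^{-1}$ produces the projective line $\PP^1$, and the identity map produces the line $L$ with a doubled origin. In both cases, the dg category of perfect complexes is a fibre product
\begin{equation}\label{E:Intro}
\Perf\bigl(\kk[z]\bigr) \times_{\Perf(\kk[z, z^{-1}])} \Perf\bigl(\kk[z]\bigr).
\end{equation}
The three categories in \eqref{E:Intro} are \emph{of finite type}, or \emph{homotopically finitely presented}, in the sense of To\"en and Vaqui\'e \cite{TV}. So is $\Perf(\PP^1)$, being the derived category of the Kronecker quiver. But $\Perf(L)$ is not of finite type, and it is not even smooth; see Example \ref{Ex:Doubled}. Categories of finite type are closed under finite colimits, whereas geometric gluing is a limit.

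\smallskip
\noindent
\textbf{Question}. Suppose that a dg category is linear over a \emph{separated} space $X$ and that, locally on $X$, it is of finite type over $\kk$. Is it of finite type over $\kk$?

\smallskip
\noindent
We show that the answer is affirmative. No assumption is needed on the field or on the singularities of $X$, and $X$ need not be quasi-projective.

\smallskip
\noindent
\textbf{Theorem} (see Theorem \ref{T:Descent}). Let $X$ be a separated algebraic space of finite type over $\kk$, let $U \to X$ be a surjective separated \'etale morphism of finite type, and let $\kC$ be a $\Perf(X)$-linear dg category. Then $\kC$ is of finite type over $\kk$ if and only if its base change $\kC_U$ is.

\smallskip
\noindent
Descent for the existence of a compact generator was established by To\"en \cite{Toen}; see also \cite{AG, SAG}. These works also treat finiteness conditions \emph{relative} to $X$. Our condition is an absolute one. For example, $\Perf(X)$ is always of finite type over $X$, but it can be of finite type over $\kk$ only if $X$ is smooth.

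\smallskip
\noindent
To\"en and Vaqui\'e proved that a smooth and proper dg category is of finite type. Our first application replaces properness over $\kk$ by coherence over an arbitrary separated base.

\smallskip
\noindent
\textbf{Theorem} (see Theorem \ref{T:Coherent}). Let $X$ be as above and let $\kC$ be a $\Perf(X)$-linear dg category whose morphism complexes on $X$ have bounded coherent cohomology. If $\kC$ is smooth over $\kk$, then it is of finite type over $\kk$.

\smallskip
\noindent
The second application concerns coherent sheaves, whose $\mathsf{Ext}$-groups are unbounded in general. It allows singular and non-reduced stacks, with wild or non-reduced stabilizers.

\smallskip
\noindent
\textbf{Theorem} (see Theorem \ref{T:Stacks}). Let $\kX$ be an algebraic stack of finite type with affine diagonal over a perfect field $\kk$. The following conditions are equivalent.
\begin{itemize}
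\item The dg category $\Dc(\kX)$ is of finite type.
\item The dg category $\Dc(\kX)$ is smooth.
\item The stack $\kX$ is separated.
\end{itemize}
If they hold, then $\Dc(\kX, \kA)$ is of finite type for every coherent $\kO_{\kX}$-algebra $\kA$.

\smallskip
\noindent
For separated schemes over a perfect field, smoothness is due to Lunts \cite{Lunts}; see also \cite{LS}. Elagin, Lunts and Schn\"urer \cite{ELS} proved it for algebras finite over a finitely generated centre, and we use their result. Homotopy finiteness for separated schemes was conjectured by Kontsevich. Efimov \cite{Efimov} proved it in characteristic zero, by means of Hironaka's theorem and the categorical resolutions of Kuznetsov and Lunts \cite{KL}. For smooth proper tame Deligne--Mumford stacks, it follows from the work of Bergh, Lunts and Schn\"urer \cite{BLS}.

\smallskip
\noindent
We use no resolution of singularities. The proofs rest on the fact that, among the functors out of a smooth category, those which factor through a category of finite type form a thick subcategory (Proposition \ref{P:Thick}). Hence it suffices to build the identity functor from such functors by cones and direct summands, and this can be done by keeping track of supports.

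\smallskip
\noindent
In characteristic zero, Efimov proves more: the derived category of a separated scheme is a quotient of a smooth and proper category by a single object. This does not follow formally from homotopy finiteness \cite{EfimovII}, and we do not prove it in positive characteristic.

\section{Some categorical prerequisites}

\subsection{Brief review of dg categories of finite type}

\noindent
Let $\Cat$ be the $\infty$-category of small dg categories over $\kk$ up to Morita equivalence. We identify it with the $\infty$-category of small idempotent complete stable $\kk$-linear $\infty$-categories \cite{Cohn} and call its objects simply \emph{categories}. All functors between them are $\kk$-linear and exact, and all operations on complexes are derived.

The tensor product of $\Cat$ preserves colimits in each variable, and $\Fun(\kC, \kD)$ denotes the corresponding category of functors. Limits and filtered colimits in $\Cat$ are computed on the underlying $\infty$-categories. In particular, filtered colimits commute with fibre products.

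\smallskip
\noindent
We put $\hC := \Ind(\kC)$. The colimit preserving endofunctors of $\hC$ form the category
$$
\End(\hC) \simeq \Ind(\kC^\circ \otimes \kC).
$$
Those which preserve compact objects form its thick subcategory $\Fun(\kC, \kC)$. For an object $E$ of $\kC$, we write $\sH_E := \RHom(E, \,-\,) \otimes_\kk E \in \End(\hC)$.

\begin{definition}
A category $\kC$ is
\begin{itemize}
\item \emph{smooth} if $\Id$ is a compact object of $\End(\hC)$;
\item \emph{of finite type} if $\kC$ is a compact object of $\Cat$.
\end{itemize}
\end{definition}

\noindent
Thus $\kC$ is smooth if and only if $\Id$ belongs to the thick subcategory generated by some $\sH_E$. Such an $E$ generates $\kC$, and $A = \RHom(E, E)$ is a perfect module over $A^e = A^\circ \otimes_\kk A$.

\smallskip
\noindent
The next facts are standard; see \cite[Section 2]{TV} and \cite{Efimov}.

\begin{theorem}\label{T:Basics}
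Categories of finite type have the following properties.
\begin{itemize}
\item Every category is a filtered colimit of categories of finite type.
\item A category of finite type is smooth.
\item Finite colimits, retracts and tensor products of categories of finite type are of finite type. In particular, this applies to the idempotent completed quotient of such a category by one object.
\item The category $\Perf(\Af^n) = \Perf\bigl(\kk[z]\bigr)^{\otimes n}$ is of finite type.
\end{itemize}
\end{theorem}

\subsection{Generalities on linear categories}

\noindent
By a \emph{space} we mean a separated algebraic space of finite type over $\kk$. For a space $X$, the quasi-coherent derived category is $D(X) = \Ind\bigl(\Perf(X)\bigr)$; see \cite[Theorem A]{HR}. Note that any morphism from an affine scheme to $X$ is affine.

\begin{theorem}\label{T:Supports}
Let $X$ be a space.
\begin{itemize}
\item Every closed subset of $X$ is the support of a perfect complex.
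\item If $K, K' \in \Perf(X)$ and $\Supp(K) \subseteq \Supp(K')$, then $K$ lies in the thick tensor ideal generated by $K'$.
\end{itemize}
\end{theorem}

\noindent
For schemes this is due to Thomason \cite{Thomason}. For algebraic spaces, see \cite[Theorem A]{HR} and \cite{Hall}.

\smallskip
\noindent
An \emph{$X$-linear category} is a $\Perf(X)$-module $\kC$ in $\Cat$. For a morphism of spaces $p: U \to X$, we put $\kC_U := \kC \otimes_{\Perf(X)} \Perf(U)$. The adjunction $(p^*, p_*)$ between $D(X)$ and $D(U)$ is $D(X)$-linear. Hence it induces an adjunction between $\hC$ and $\hC_U := \Ind(\kC_U)$, and
\begin{equation}\label{E:Projection}
p_*(p^* M \otimes K) \simeq M \otimes p_* K \quad \mbox{for } M \in \hC, \ K \in D(U).
\end{equation}
If $U$ is affine, then the objects $p^*E$ with $E \in \kC$ generate $\kC_U$. For any space $S$ we have $\Perf(X \times S) \simeq \Perf(X) \otimes \Perf(S)$, see \cite{BFN}, and so $\kC_{X \times S} \simeq \kC \otimes \Perf(S)$.

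For $E, F \in \kC$, the \emph{morphism complex} $\kH_X(E, F) \in D(X)$ is determined by
$$
\RHom_X\bigl(Q, \kH_X(E, F)\bigr) \simeq \RHom_{\kC}(E \otimes Q, F) \quad \mbox{for } Q \in \Perf(X).
$$
By \eqref{E:Projection}, it satisfies
\begin{equation}\label{E:Hom}
\RHom_{\kC_U}(p^*E, p^*F) \simeq \RG\bigl(U, p^*\kH_X(E, F)\bigr).
\end{equation}

\begin{theorem}\label{T:Sheaf}
Let $\kC$ be an $X$-linear category. The assignment $U \mapsto \hC_U$ is a sheaf for the \'etale topology, and an object of $\hC$ is compact if and only if it is compact \'etale locally on $X$. Consequently, $U \mapsto \kC_U$ is a sheaf as well.
\end{theorem}

\noindent
We refer to \cite[Sections 10.2 and 10.3]{SAG} for this result; see also \cite{Toen, AG}.

\begin{lemma}\label{L:Push}
Let $q: Y' \to Y$ be an affine \'etale morphism of spaces and let $K$ be a perfect complex on $Y'$ whose support is proper over $Y$. Then $q_*K$ is perfect, and its support is $q\bigl(\Supp(K)\bigr)$.
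\end{lemma}

\begin{proof}
The support of $K$ is affine and proper over $Y$, hence finite. Since $q$ is affine, $q_*K$ has bounded coherent cohomology with the stated support. Since $q$ is also flat, $q_*K$ has finite Tor-dimension.
\end{proof}

\section{Functors of finite type}

\begin{definition}
A functor $\kC \to \kD$ is \emph{of finite type} if it is isomorphic to a composition $\kC \to \kT \to \kD$, where $\kT$ is a category of finite type.
\end{definition}

\noindent
A category is of finite type if and only if its identity functor is, because categories of finite type are closed under retracts.

\begin{lemma}\label{L:FullyFaithful}
Let $\kC$ be a smooth category and $\kD = \varinjlim \kD_\alpha$ be a filtered colimit in $\Cat$. Then the functor
\begin{equation}\label{E:Colimit}
\varinjlim \Fun(\kC, \kD_\alpha) \lar \Fun(\kC, \kD)
\end{equation}
is fully faithful, and its essential image is a thick subcategory.
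\end{lemma}

\begin{proof}
Let $E$ be a generator of $\kC$ and $A = \RHom(E, E)$. For any two functors $\sF, \sG: \kC \to \kD'$ we have
$$
\RHom(\sF, \sG) \simeq \RHom_{A^e}\bigl(A, \RHom_{\kD'}(\sF E, \sG E)\bigr),
$$
naturally in $\kD'$. Morphism complexes in a filtered colimit of categories are the colimits of the morphism complexes. The functor $\RHom_{A^e}(A, \,-\,)$ preserves colimits, since $A$ is perfect over $A^e$. Hence \eqref{E:Colimit} is fully faithful. Its source is stable and idempotent complete, so its essential image is thick.
\end{proof}

\begin{proposition}\label{P:Thick}
Let $\kC$ be a smooth category.
\begin{itemize}
\item For any $\kD$, the functors of finite type form a thick subcategory of $\Fun(\kC, \kD)$.
\item If $\Id_{\kC}$ lies in the thick subcategory generated by endofunctors of finite type, then $\kC$ is of finite type.
\end{itemize}
\end{proposition}

\begin{proof}
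Write $\kD = \varinjlim \kD_\alpha$, where the colimit is filtered and all $\kD_\alpha$ are of finite type. Any functor from a category of finite type to $\kD$ lifts to some $\kD_\alpha$. Therefore the functors of finite type are exactly those in the essential image of \eqref{E:Colimit}, and Lemma \ref{L:FullyFaithful} gives the first claim. The second claim is the case $\kD = \kC$.
\end{proof}

\section{\'Etale descent}

\noindent
In this section, $X$ is a space and $\kC$ is an $X$-linear category. The words ``smooth'' and ``of finite type'', applied to categories, always refer to the ground field $\kk$.

\subsection{Descent of smoothness}
The category $\kC^\circ \otimes \kC$ is $(X \times X)$-linear. The resulting action of $D(X \times X)$ on $\End(\hC)$ is given by
$$
(P \boxtimes Q) \cdot \Phi = \Phi(\,-\, \otimes P) \otimes Q.
$$
Let $p: U \to X$ be an \'etale morphism of spaces. The base change of $\End(\hC)$ to $U \times U$ is $\End(\hC_U)$, and the pull-back of $\Phi$ is $p^* \Phi\, p_*$.

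A complex $N \in D(U \times_X U)$ is the kernel of a $D(X)$-linear endofunctor of $D(U)$. After tensoring with $\hC$, it defines an endofunctor $\Phi_N$ of $\hC_U$. Base change and the projection formula give
\begin{equation}\label{E:Kernels}
\Phi_{\kO} \simeq p^*p_*, \quad \Phi_{\kO_\Delta} \simeq \Id \quad \mbox{and} \quad K \cdot \Phi_N \simeq \Phi_{K|_{U \times_X U} \otimes N} \quad \mbox{for } K \in D(U \times U).
\end{equation}
Here $\Delta \cong U$ is the diagonal. As $p$ is separated and \'etale, we have $U \times_X U = \Delta \sqcup R$. Therefore
\begin{equation}\label{E:Split}
p^*p_* \simeq \Id \oplus \Phi_{\kO_R}.
\end{equation}

\noindent
For perfect complexes on a scheme, the next argument amounts to the familiar relation between smoothness and the structure sheaf of the diagonal; see \cite{Lunts, LS}.

\begin{proposition}\label{P:Smooth}
Let $p: U \to X$ be a surjective \'etale morphism of spaces. Then $\kC$ is smooth if and only if $\kC_U$ is smooth.
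\end{proposition}

\begin{proof}
If $\Id_{\hC}$ is compact, then so is its pull-back $p^*p_*$. By \eqref{E:Split}, $\kC_U$ is smooth.

Conversely, let $\kC_U$ be smooth. Since $X$ is separated, the diagonal is closed in $X \times X$ and $R$ is closed in $U \times U$. Let $j: V \to X \times X$ and $j': W \to U \times U$ be their open complements. Then $V$ and $W$ form an \'etale covering of $X \times X$.

The restriction of $j_*\kO_V$ to the diagonal is zero. By \eqref{E:Kernels}, applied with $U = X$, we get $j_*\kO_V \cdot \Id_{\hC} = 0$. This means that $\Id_{\hC}$ restricts to zero on $V$. In the same way, $\Phi_{\kO_R}$ restricts to zero on $W$. By \eqref{E:Split}, the p-ull-back of $\Id_{\hC}$ to $W$ is therefore the restriction of $\Id_{\hC_U}$, which is compact. Theorem \ref{T:Sheaf} shows that $\Id_{\hC}$ is compact.
\end{proof}

\subsection{Moving a covering to a projective space}
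The next lemma lets us trade an \'etale covering of $X$ for the standard covering of a projective space. We denote the standard affine charts of $\PP^r$ by $S_0, \dots, S_r$.

\begin{lemma}\label{L:Geometry}
Let $p: U \to X$ be a surjective \'etale morphism with $U$ affine. There exist $r \ge 0$ and a closed subset $Z \subseteq X \times \PP^r$ with the following properties.
\begin{itemize}
\item The projection $Z \to X$ is surjective.
\item For each $0 \le i \le r$, there is a closed subset $Z_i \subseteq U \times S_i$ which is proper over $X \times S_i$ and whose image is $Z \cap (X \times S_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Chow's lemma for algebraic spaces \cite[Theorem IV.3.1]{Knutson}, there is a proper surjective morphism $Y_0 \to X$ with $Y_0$ a quasi-projective scheme. For each irreducible component of $Y_0$, taken with the reduced structure, choose a finite extension of its function field which splits the generic fibre of $U \times_X Y_0$. Let $Y$ be the disjoint union of the normalizations of the components in these extensions. Then $Y$ is normal and quasi-projective, and $h: Y \to X$ is proper and surjective.

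Every connected component of $U \times_X Y$ is separated, \'etale and birational over a component of $Y$. By Zariski's main theorem, it is an open subscheme of $Y$. Hence $Y$ is covered by open subsets on which $h$ lifts to $U$.

Choose sections $s_0, \dots, s_r$ of a power of an ample line bundle on $Y$ whose non-vanishing loci $Y(i)$ cover $Y$ and refine this covering. They define a morphism $g: Y \to \PP^r$ with $g^{-1}(S_i) = Y(i)$. The morphism $(h, g): Y \to X \times \PP^r$ is proper, because $h$ is proper. Let $Z$ be its image.

For each $i$, the proper morphism $Y(i) \to X \times S_i$ lifts to $U \times S_i$. The lift is proper too, since $p$ is separated. Its image $Z_i$ has the required properties.
\end{proof}

\subsection{Descent of homotopy finiteness}

\begin{proposition}\label{P:Down}
Let $p: U \to X$ be a surjective \'etale morphism with $U$ affine. If $\kC_U$ is of finite type, then so is $\kC$.
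\end{proposition}

\begin{proof}
By Proposition \ref{P:Smooth}, the category $\kC$ is smooth. Write it as a filtered colimit $\kC = \varinjlim \kT_\alpha$ of categories of finite type. These categories carry no $X$-linear structure. For a space $S$, put
$$
\kE(S) := \varinjlim \Fun\bigl(\kC, \kT_\alpha \otimes \Perf(S)\bigr).
$$
By Lemma \ref{L:FullyFaithful}, this is a thick subcategory of $\Fun\bigl(\kC, \kC \otimes \Perf(S)\bigr)$. It contains all functors of finite type. Each $K \in \Perf(X \times S)$ defines a functor
$$
\sT_K: \kC \lar \kC_{X \times S} \simeq \kC \otimes \Perf(S), \qquad E \mapsto \mathrm{pr}_X^*E \otimes K.
$$
Consider the thick subcategory
$$
\kJ(S) := \bigl\{K \in \Perf(X \times S) \,\big|\, \sT_K \in \kE(S)\bigr\}.
$$
The category $\kE(S)$ is stable under precomposition with endofunctors of $\kC$ and under the action of $\Perf(S)$. Hence $\kJ(S)$ is stable under tensoring with external products. These generate $\Perf(X \times S)$, so $\kJ(S)$ is a thick tensor ideal. We shall prove that $\kO_X \in \kJ(\Spec \kk)$.

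\smallskip
\noindent
\emph{Step 1: membership in $\kJ(S)$ is Zariski local on $S$.} Let $S = S' \cup S''$ be an open covering. By Theorem \ref{T:Sheaf}, the assignment $S \mapsto \kT \otimes \Perf(S)$ is a sheaf for any category $\kT$. Both $\Fun(\kC, \,-\,)$ and filtered colimits preserve fibre products. Therefore
$$
\kE(S) \simeq \kE(S') \times_{\kE(S' \cap S'')} \kE(S'').
$$
Suppose that a functor $\sF: \kC \to \kC \otimes \Perf(S)$ has restrictions in $\kE(S')$ and $\kE(S'')$. Its gluing isomorphism belongs to $\kE(S' \cap S'')$, because this subcategory is \emph{full}. Hence $\sF \in \kE(S)$. Finite open coverings follow by induction.

\smallskip
\noindent
\emph{Step 2: a kernel on $X \times \PP^r$.} Let $Z$ and $Z_i$ be as in Lemma \ref{L:Geometry}. Choose perfect complexes $K$ on $X \times \PP^r$ and $K_i$ on $U \times S_i$ with supports $Z$ and $Z_i$. Let $q: U \times S_i \to X \times S_i$ be the base change of $p$. By Lemma \ref{L:Push}, the complex $q_*K_i$ is perfect with support $Z \cap (X \times S_i)$. The functor
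$$
\sG_i: \hC_U \lar \hC_{X \times S_i}, \qquad M \mapsto q_*\bigl(\mathrm{pr}_U^* M \otimes K_i\bigr)
$$
satisfies $\sG_i \circ p^* \simeq \sT_{q_*K_i}$ by \eqref{E:Projection}. In particular, it takes the generators $p^*E$ of $\kC_U$ to compact objects, so it restricts to a functor $\kC_U \to \kC_{X \times S_i}$.

Thus $\sT_{q_*K_i}$ factors through $\kC_U$, which is of finite type. Hence $q_*K_i \in \kJ(S_i)$. The restriction of $K$ to $X \times S_i$ has the same support as $q_*K_i$, so it lies in $\kJ(S_i)$ by Theorem \ref{T:Supports}. By Step 1, we have $K \in \kJ(\PP^r)$.

\smallskip
\noindent
\emph{Step 3: return to $X$.} Let $G := \kO \oplus \kO(1) \oplus \dots \oplus \kO(r)$ on $\PP^r$. The functor
$$
\RG(\PP^r, G \otimes \,-\,): \Perf(\PP^r) \lar \Perf(\kk)
$$
induces functors $\kT \otimes \Perf(\PP^r) \to \kT$, natural in $\kT$. Composition with them takes $\kE(\PP^r)$ to $\kE(\Spec \kk)$. It takes $\sT_K$ to $\sT_Q$, where
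$$
Q := (\mathrm{pr}_X)_*\bigl(K \otimes \mathrm{pr}_{\PP^r}^* G\bigr) \in \Perf(X).
$$
Hence $Q \in \kJ(\Spec \kk)$.

For any geometric point $x$ of $X$, the restriction of $K$ to the fibre over $x$ is non-zero, since $Z \to X$ is surjective. As $G^\vee$ generates the derived category of the fibre, base change shows that $x \in \Supp(Q)$. So $\Supp(Q) = X$, and $\kO_X \in \kJ(\Spec \kk)$ by Theorem \ref{T:Supports}. In other words, $\Id_{\kC} = \sT_{\kO_X}$ factors through some $\kT_\alpha$.
\end{proof}

\begin{proposition}\label{P:Up}
Let $p: U \to X$ be a surjective \'etale morphism with $U$ affine. If $\kC$ is of finite type, then so is $\kC_U$.
\end{proposition}

\begin{proof}
The category $\kC_U$ is smooth by Proposition \ref{P:Smooth}. Choose a closed embedding $(x_1, \dots, x_n): U \to \Af^n$. Together with $p$, it gives a closed embedding $\imath: U \to X \times \Af^n$.

The structure sheaf of the graph of $U$ in $U \times \Af^n$ has a Koszul resolution. Its direct image in $X \times \Af^n$ is $\imath_*\kO_U$, which is therefore perfect by Lemma \ref{L:Push}. By \eqref{E:Projection}, the functor $\imath_*$ takes the generators $p^*E$ of $\kC_U$ to compact objects. Hence the endofunctor $\imath^*\imath_*$ of $\kC_U$ factors through $\kC \otimes \Perf(\Af^n)$ and is of finite type.

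By derived base change, $\imath^*\imath_* \simeq \Phi_N$, where $N$ is the Koszul complex of the functions $x_j \otimes 1 - 1 \otimes x_j$ on $U \times_X U$. These functions vanish on the open and closed subscheme $\Delta$. So $\kO_\Delta$ is a direct summand of $N$, and $\Id$ is a direct summand of $\imath^*\imath_*$. Now apply Proposition \ref{P:Thick}.
\end{proof}

\begin{theorem}\label{T:Descent}
Let $U \to X$ be a surjective \'etale morphism of spaces and $\kC$ be an $X$-linear category. Then $\kC$ is of finite type if and only if $\kC_U$ is of finite type.
\end{theorem}

\begin{proof}
Choose a surjective \'etale morphism $V \to U$ with $V$ affine. By Propositions \ref{P:Down} and \ref{P:Up}, each of the two conditions holds if and only if $\kC_V$ is of finite type.
\end{proof}

\subsection{Smooth categories with coherent morphism complexes}
For $X = \Spec \kk$, the next statement is the theorem of To\"en and Vaqui\'e \cite[Corollary 2.13]{TV}. We do not require $\kC$ to be smooth relative to $X$.

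\begin{theorem}\label{T:Coherent}
Let $\kC$ be an $X$-linear category such that $\kH_X(E, F)$ has bounded coherent cohomology for all $E, F \in \kC$. If $\kC$ is smooth, then it is of finite type.
\end{theorem}

\begin{proof}
Choose a surjective \'etale morphism $U \to X$ with $U$ affine. By Theorem \ref{T:Descent}, it suffices to treat $\kD := \kC_U$, which is smooth by Proposition \ref{P:Smooth}. A closed embedding $U \to \Af^n = \Spec P$ makes $\kD$ a $P$-linear category. By \eqref{E:Hom}, its morphism complexes have bounded finitely generated cohomology over $P$. So they are perfect over $P$.

Choose $E \in \kD$ such that $\Id$ lies in the thick subcategory generated by $\sH_E$. Let $K \in D(\Af^n \times \Af^n)$ be the structure sheaf of the diagonal. Then $K \cdot \Id$ lies in the thick subcategory generated by
$$
K \cdot \sH_E \simeq \RHom(E, \,-\,) \otimes_P E.
$$
This functor factors as $\kD \to \Perf(P) \to \kD$, so it is of finite type. On the other hand, \eqref{E:Kernels} and the Koszul resolution of $K$ give
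$$
K \cdot \Id \simeq \bigoplus_{j=0}^n \Id[j]^{\oplus \binom{n}{j}}.
$$
Proposition \ref{P:Thick} shows that $\kD$ is of finite type.
\end{proof}

\section{Coherent sheaves: local theory}

\noindent
From now on, the field $\kk$ is \emph{perfect}. We call a $\kk$-algebra \emph{module-finite} if it is a finitely generated module over a finitely generated central subalgebra. Such an algebra $\Lambda$ is noetherian, and so is $\Lambda^e$. The following is a result of Elagin, Lunts and Schn\"urer \cite{ELS}.

\begin{theorem}\label{T:ELS}
For any module-finite algebra $\Lambda$, the category $D^b(\Lambda\md)$ is smooth. In particular, it has a generator.
\end{theorem}

\subsection{Auslander algebra of a pair of ideals}
Let $I$ and $J$ be two-sided ideals of a module-finite algebra $\Lambda$ with $IJ = 0$, and put $\bar\Lambda := \Lambda/I$. The subalgebra
$\left(\begin{smallmatrix} \Lambda & \Lambda \\ J & \Lambda \end{smallmatrix}\right)$
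of $\Mat_2(\Lambda)$ contains
$\left(\begin{smallmatrix} 0 & I \\ 0 & I \end{smallmatrix}\right)$
as a two-sided ideal. The quotient is the module-finite algebra
\begin{equation}\label{E:Auslander}
B := \left(\begin{array}{cc} \Lambda & \bar\Lambda \\ J & \bar\Lambda \end{array}\right).
\end{equation}

\begin{remark}
Algebras of this kind go back to Auslander \cite{Auslander}. They are applied to nilpotent thickenings in \cite{KL, Efimov}. The shape \eqref{E:Auslander} is that of the Auslander order of a nodal order in \cite{BD}. As in that paper, we use one corner to decompose the derived category and the other to recover $D^b(\Lambda\md)$ as a quotient.
\end{remark}

\begin{proposition}\label{P:Gluing}
If $D^b(\Lambda/I\md)$ and $D^b(\Lambda/J\md)$ are of finite type, then so is $D^b(\Lambda\md)$.
\end{proposition}

\begin{proof}
Let $e$ and $f$ be the first and the second diagonal idempotent of $B$. Then $eBe = \Lambda$ and $fBf = \bar\Lambda$. The right $\bar\Lambda$-module $Bf$ is free of rank two, so multiplication identifies $Bf \otimes_{\bar\Lambda} fB$ with the ideal
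$\left(\begin{smallmatrix} J & \bar\Lambda \\ J & \bar\Lambda \end{smallmatrix}\right)$.
We get an exact sequence of $B$-bimodules
$$
0 \lar Bf \otimes_{\bar\Lambda} fB \lar B \lar \Lambda/J \lar 0.
$$
The first two terms are projective right $B$-modules. Hence $\Lambda/J$ is a perfect right $B$-module, and we have an exact triangle of endofunctors of $D^b(B\md)$:
$$
Bf \otimes_{\bar\Lambda} f(\,-\,) \lar \Id \lar (\Lambda/J) \otimes_B \,-\, \lar .
$$
Its left term factors through $D^b(\bar\Lambda\md)$, and its right term factors through $D^b(\Lambda/J\md)$. By Theorem \ref{T:ELS} and Proposition \ref{P:Thick}, the category $D^b(B\md)$ is of finite type.

The exact functor $M \mapsto eM$ identifies $\Lambda\md$ with the Serre quotient of $B\md$ by $(B/BeB)\md$. By \cite[Theorem 3.2]{Miyachi}, the category $D^b(\Lambda\md)$ is the Verdier quotient of $D^b(B\md)$ by the thick subcategory generated by $(B/BeB)\md$. By Theorem \ref{T:ELS}, applied to $B/BeB$, this subcategory is generated by one object. We conclude by Theorem \ref{T:Basics}.
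\end{proof}

\subsection{Prime algebras}
The next proof is a functorial version of the use of the Noether different by Iyengar and Takahashi \cite{IT}.

\begin{proposition}\label{P:Prime}
Let $\Lambda$ be a prime module-finite algebra. Suppose that $D^b(\Lambda/s\Lambda\md)$ is of finite type for every non-zero central element $s$. Then $D^b(\Lambda\md)$ is of finite type.
\end{proposition}

\begin{proof}
The centre $C$ of $\Lambda$ is a finitely generated domain. The algebra $\Lambda$ is torsion free over $C$ and becomes central simple over its field of fractions. As $\kk$ is perfect, there is a Noether normalization $P = \kk[x_1, \dots, x_n] \subseteq C$ whose extension of fraction fields is separable \cite[Theorem 4.2.2]{SH}. Let $F$ be the fraction field of $P$. Then $\Lambda_F := F \otimes_P \Lambda$ is a separable $F$-algebra.

Let $N \in D^b(\Lambda^e\md)$ be the derived tensor product $\Lambda \otimes_P \Lambda$ and $\mu: N \to \Lambda$ be the multiplication. Invert the central elements $s \otimes 1$ of $\Lambda^e$ for all $0 \ne s \in P$. Then $\mu$ becomes the map $\Lambda_F \otimes_F \Lambda_F \to \Lambda_F$, which has a bimodule section. Morphisms in $D^b(\Lambda^e\md)$ commute with central localization. Hence there are $\sigma: \Lambda \to N$ and $0 \ne s \in P$ such that $\mu\sigma = s$.

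Passing to endofunctors of $D^b(\Lambda\md)$, we see that $s: \Id \to \Id$ has two properties.
\begin{itemize}
\item It factors through $N \otimes_\Lambda \,-\, \simeq \Lambda \otimes_P \,-\,$. This functor is of finite type, since it factors through $D^b(P\md) = \Perf(P)$.
\item Its cone is $(\Lambda/s\Lambda) \otimes_\Lambda \,-\,$. This functor is of finite type, since it factors through $D^b(\Lambda/s\Lambda\md)$.
\end{itemize}
By Theorem \ref{T:ELS} and Proposition \ref{P:Thick}, the endofunctors of finite type form a thick subcategory. In the corresponding Verdier quotient, $s: \Id \to \Id$ is both zero and invertible. So $\Id$ vanishes in the quotient, which means that it is of finite type.
\end{proof}

\begin{corollary}\label{C:Local}
For any module-finite algebra $\Lambda$, the category $D^b(\Lambda\md)$ is of finite type.
\end{corollary}

\begin{proof}
By noetherian induction, we may assume that $\Lambda \ne 0$ and that the claim holds for all its proper quotients. If $\Lambda$ is prime, apply Proposition \ref{P:Prime}. Otherwise there are non-zero ideals $I$ and $J$ with $IJ = 0$, and Proposition \ref{P:Gluing} applies.
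\end{proof}

\section{Coherent sheaves: global theory}

\noindent
Let $\kX$ be an algebraic stack of finite type over $\kk$ with affine diagonal. It is separated if and only if its diagonal is finite. For a coherent $\kO_{\kX}$-algebra $\kA$, let $D(\kX, \kA)$ be the category of left $\kA$-modules in the quasi-coherent derived category $D(\kX)$. The objects with bounded coherent cohomology form the subcategory $\Dc(\kX, \kA)$. We omit $\kA$ when $\kA = \kO_{\kX}$.

\subsection{Separated stacks}
We need the theorem of Keel and Mori \cite{KM}, together with the local description provided by its proof; see also \cite{Conrad, Rydh}.

\begin{theorem}\label{T:KeelMori}
If $\kX$ has finite diagonal, then it has a coarse moduli space $\pi: \kX \to X$ with the following properties.
\begin{itemize}
\item $X$ is a separated algebraic space of finite type over $\kk$, and $\pi$ is proper and quasi-finite.
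\item There is a surjective \'etale morphism $p: U \to X$ with $U$ affine, such that $\kX_U := \kX \times_X U$ admits a finite flat surjective morphism $q: V \to \kX_U$ from a scheme.
\end{itemize}
\end{theorem}

\noindent
We keep this notation in the next two lemmas. The morphism $V \to U$ is proper and quasi-finite, hence finite. In particular, $V$ is affine.

\begin{lemma}\label{L:Morita}
There is a module-finite algebra $\Lambda$ such that $\Dc(\kX_U, \kA) \simeq D^b(\Lambda\md)$.
\end{lemma}

\begin{proof}
The sheaf $q_*\kO_V$ is locally free of finite rank. Put $\kP := \kA \otimes (q_*\kO_V)^\vee$. For any $M \in D(\kX_U, \kA)$, we have
$$
\RHom_{\kA}(\kP, M) \simeq \RG(\kX_U, q_*\kO_V \otimes M) \simeq \RG(V, q^*M).
$$
As $V$ is affine and $q$ is faithfully flat, this functor is $t$-exact and conservative, and it preserves direct sums. Thus $\kP$ is a compact generator whose derived endomorphism algebra is concentrated in degree zero. The opposite algebra $\Lambda$ is isomorphic to $\Gamma(V, q^*\kP)$ as an $\kO(U)$-module, so it is module-finite. We obtain a $t$-exact equivalence $D(\kX_U, \kA) \simeq D(\Lambda)$.

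A sheaf $M$ is coherent if and only if $\Gamma(V, q^*M)$ is finitely generated over $\kO(U)$, or equivalently over $\Lambda$. Hence the equivalence restricts to the required one.
\end{proof}

\begin{lemma}\label{L:BaseChange}
View $\kC := \Dc(\kX, \kA)$ as an $X$-linear category by means of $\pi^*$. Then the pull-back induces an equivalence $\kC_U \to \Dc(\kX_U, \kA)$.
\end{lemma}

\begin{proof}
We also write $p$ for the morphism $\kX_U \to \kX$. For $E, F \in \kC$, adjunction gives $\kH_X(E, F) \simeq \pi_* \mathcal{RH}om_{\kA}(E, F)$. Locally, $E$ has a bounded above resolution by free $\kA$-modules of finite rank, and $F$ is bounded. Hence $\mathcal{RH}om_{\kA}(E, F)$ is bounded below and has coherent cohomology, and its formation commutes with flat base change. The direct image of a bounded below complex commutes with flat base change as well. By \eqref{E:Hom}, our functor is fully faithful on the generators $p^*E$. So it is fully faithful, and its essential image is thick.

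Let $M$ be a coherent $\kA$-module on $\kX_U$. Since $p$ is affine and \'etale, $M$ is a direct summand of $p^*p_*M$, just as in \eqref{E:Split}. The sheaf $p_*M$ is the filtered union of its coherent subsheaves \cite[Proposition 15.4]{LMB}, and hence of its coherent $\kA$-submodules $M_\beta$. The split embedding $M \to p^*p_*M$ factors through some $p^*M_\beta$. Thus $M$ is a direct summand of $p^*M_\beta$ and lies in the essential image. Coherent modules generate $\Dc(\kX_U, \kA)$, so the functor is essentially surjective.
\end{proof}

\subsection{Smoothness forces separatedness}

\begin{proposition}\label{P:Converse}
If $\Dc(\kX)$ is smooth, then the diagonal of $\kX$ is finite.
\end{proposition}

\begin{proof}
Let $\kC := \Dc(\kX)$. Choose a smooth surjective morphism $v: V = \Spec C \to \kX$. As the diagonal of $\kX$ is affine, $v$ is affine and $V \times_{\kX} V$ is an affine scheme.

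Let $\Psi: \hC \to D(\kX)$ be the colimit preserving extension of the inclusion of $\kC$. Let $M \in \hC$ be the value of its right adjoint on the sheaf $v_*\kO_V$. The algebra $C$ acts on $v_*\kO_V$, hence on $M$, and the counit $\Psi(M) \to v_*\kO_V$ is $C$-linear.

We claim that the counit is an isomorphism. Write $v_*\kO_V$ as the filtered union of its coherent subsheaves $M_\beta$. For $E \in \kC$, the functor $\RHom(E, \,-\,)$ commutes with filtered colimits of quasi-coherent sheaves. Indeed, this holds for the local $\mathsf{Ext}$-sheaves and for the cohomology of $\kX$, and the local-to-global spectral sequence is bounded below in both degrees. Therefore $M \simeq \varinjlim M_\beta$ in $\hC$, which proves the claim.

Consider the exact functor
$$
\Theta: \End(\hC) \lar D(C \otimes_\kk C), \qquad \Phi \mapsto \RG\bigl(V, v^*\Psi\Phi(M)\bigr),
$$
where the first copy of $C$ acts through $M$. For $E \in \kC$, we have
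$$
\Theta(\sH_E) \simeq \RHom_V(v^*E, \kO_V) \otimes_\kk \RG(V, v^*E).
$$
Each cohomology module of this complex is finitely generated over the noetherian ring $C \otimes_\kk C$. The complexes with this property form a thick subcategory. Since $\kC$ is smooth, this subcategory contains
$$
\Theta(\Id) \simeq \RG(V, v^*v_*\kO_V) \simeq \kO(V \times_{\kX} V).
$$
So the affine morphism $V \times_{\kX} V \to V \times V$ is finite. It is the base change of the diagonal of $\kX$ along a smooth covering. Hence the diagonal is finite.
\end{proof}

\begin{theorem}\label{T:Stacks}
Let $\kX$ be an algebraic stack of finite type with affine diagonal over a perfect field. The following conditions are equivalent.
\begin{enumerate}
\item $\kX$ is separated.
\item $\Dc(\kX, \kA)$ is of finite type for every coherent $\kO_{\kX}$-algebra $\kA$.
\item $\Dc(\kX)$ is of finite type.
\item $\Dc(\kX)$ is smooth.
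\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). Let $X$ and $U$ be as in Theorem \ref{T:KeelMori} and put $\kC := \Dc(\kX, \kA)$. By Lemmas \ref{L:BaseChange} and \ref{L:Morita}, we have $\kC_U \simeq D^b(\Lambda\md)$ for a module-finite algebra $\Lambda$. This category is of finite type by Corollary \ref{C:Local}, so Theorem \ref{T:Descent} gives (2).

Clearly (2) implies (3). By Theorem \ref{T:Basics}, (3) implies (4). Finally, (4) implies (1) by Proposition \ref{P:Converse}.
\end{proof}

\section{Some examples}

\begin{example}\label{Ex:Doubled}
The line $L$ with a doubled origin is regular and has affine diagonal, but it is not separated. By Proposition \ref{P:Converse}, whose proof works over any field, the category $\Perf(L) = \Dc(L)$ is not smooth. So the separatedness of $X$ cannot be dropped from Theorem \ref{T:Descent}.
\end{example}

\begin{example}
Let an affine group scheme $G$ of finite type over $\kk$ act on a separated scheme $Y$ of finite type. The stack $[Y/G]$ has affine diagonal. By Theorem \ref{T:Stacks}, the equivariant derived category $\Dc\bigl([Y/G]\bigr)$ is of finite type precisely when the action is proper. In particular, it is of finite type for every finite group scheme $G$, with no restriction on its order or on the singularities of $Y$.
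\end{example}

\begin{example}
Let $2g - 2 + n > 0$. The moduli stack $\overline{\mathcal{M}}_{g,n}$ of stable curves has finite diagonal in every characteristic, although it need not be tame. Hence $\Dc(\kX)$ is of finite type for each of its locally closed substacks $\kX$.
\end{example}

\begin{example}
Let $X$ be a space and $\alpha \in H^2_{\mathrm{\acute{e}t}}(X, \mathbb{G}_m)$. The $\alpha$-twisted perfect complexes form an $X$-linear category $\Perf(X, \alpha)$, which is \'etale locally equivalent to $\Perf(X)$; see \cite{Toen}. For any $X$-linear category $\kC$, Theorem \ref{T:Descent} shows that $\kC \otimes_{\Perf(X)} \Perf(X, \alpha)$ is of finite type if and only if $\kC$ is. The class $\alpha$ may have infinite order, in which case no Azumaya algebra represents it.
\end{example}

\begin{remark}
Theorems \ref{T:Descent} and \ref{T:Coherent} hold over any field, but Theorem \ref{T:Stacks} requires a perfect one. If $\kk'$ is a finite inseparable extension of $\kk$, then $\Dc(\Spec \kk')$ is not smooth over $\kk$.
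\end{remark}

\end{document}
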